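# Normalized Solutions of the Einstein–Vlasov System Far from Spherical Symmetry: Rings and Thin Disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct regular, asymptotically flat, stationary and axisymmetric solutions of the Einstein–Vlasov system which are far from spherical symmetry. The rest mass is prescribed, the cut-off energy appears as a Lagrange multiplier, and the speed of light $c$ is large. We first treat the ansatz $(E_0-E)_+^k\psi(L)$, with no smallness condition on the dependence on the angular momentum $L$. These solutions include rotating rings, and they converge to Newtonian ground states as $c\to\infty$. We then show that, under mild conditions, every axisymmetric steady state of the Vlasov–Poisson system is a nonrelativistic limit, whether or not it is nondegenerate. Finally, we construct arbitrarily thin self-gravitating disks with prescribed surface density. This answers two existence questions listed by Ames and Andréasson.

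**AMS** Subject Classification: 83C05, 35Q83, 35Q76, 85A05, 49J35.

## 1 Introduction

The subject of this paper is the stationary Einstein–Vlasov system
$$
G^{\mu\nu}(g)=\frac{8\pi}{c^4}T^{\mu\nu},\qquad T^{\mu\nu}=\frac{c}{\sqrt{-g}}\int_{\mathbb R^3}f\,\frac{p^\mu p^\nu}{p^0}\,dp,\qquad \{f,E\}=0. \tag{EV}
$$
Here $g$ is a Lorentzian metric on $\mathbb R\times\mathbb R^3$ independent of $x^0=ct$, and $G$ is its Einstein tensor. The particle density $f(x,p)\ge0$ depends on $x\in\mathbb R^3$ and on the covariant momenta $p=(p_1,p_2,p_3)$, and $\{\cdot,\cdot\}$ is the Poisson bracket. The particle mass and the gravitational constant equal $1$. The particle energy $E(x,p)$, with the rest energy removed, and the angular momentum $L$ are defined by
$$
g^{\mu\nu}p_\mu p_\nu=-c^2,\quad p^0>0,\quad p_0=-c-E/c,\qquad L=x_1p_2-x_2p_1 .
$$
If $g$ is axisymmetric, every $C^1$ function of $E$ and $L$ solves $\{f,E\}=0$.

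### 1.1 Motivations

The system (EV) models galaxies and star clusters in general relativity. Its spherically symmetric solutions have been studied since Rein and Rendall [21]. Much less is known in axial symmetry.

Andréasson, Kunze and Rein obtained static [6] and rotating [7] solutions by deforming a spherical Newtonian state, following Rein's work [20] on the Vlasov–Poisson system. Thaller [25] treated charged particles. All these solutions are close to spherical symmetry. Jabiri [15] placed a small amount of Vlasov matter around a Kerr black hole. The known exact disks, such as [18], have zero thickness and distributional curvature. In Newtonian gravity there are disks of zero thickness [19] and global families of rotating states [23].

Numerically, one finds strongly non-spherical solutions of (EV), in particular rings [3, 4, 22]. In their review [2], Ames and Andréasson list the following open problems.

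1. Prove the existence of stationary axisymmetric solutions which are far from spherically symmetric.
2. Decide whether there are stationary solutions shaped like thin disks.

One obstacle is that the implicit function theorem needs a nondegenerate Newtonian state. Nondegeneracy is not known in general away from spherical symmetry.

Our approach comes from the work of Chen, Ding, Guo and Wang [9] on nonlinear Dirac equations, which builds on Coti Zelati and Nolasco [10]. They take $c$ large, prescribe the mass, and leave the frequency free as a multiplier. They remove the indefinite directions of the action by a reduction and minimize over the remaining ones. The resulting solutions converge to nonrelativistic ground states, and nondegeneracy is never used. We carry this scheme over to (EV). The cut-off energy replaces the frequency, and the indefinite directions are the multiplier and the non-Newtonian part of the metric. For states which are not minimizers, we add finitely many further parameters to the multiplier.

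Several other tools are borrowed. The use of the Newtonian limit in a harmonic-type gauge follows [5, 13]. The Newtonian minimization is the energy-Casimir method of [12, 26], and the finite-dimensional reduction is in the spirit of [1]. Lemma 4.1 adapts the moment proof of local uniqueness for the Radon transform [24]. Formula (5.6) is a version of the contour integral of Hunter and Qian [14]. What we add to it is a proof of positivity up to the centre and the rim of a thin disk.

### 1.2 Main Results

Write $r=(x_1^2+x_2^2)^{1/2}$ and $z=x_3$. A function or tensor is *symmetric* if it is invariant under rotations about the $z$-axis and under $z\mapsto-z$. We use two assumptions on the ansatz.

$(\Phi_1)$ $\Phi\in C^{1,\beta}_{loc}(\mathbb R^2,[0,\infty))$ for some $\beta\in(0,1)$, and $\Phi(E,L)=0$ for $E\ge0$.

$(\Phi_2)$ If $\Phi(E,L)>0$ and $E'<E$, then $\Phi(E',L)>0$.

A *normalized solution* of mass $M>0$ is a triple $(g,f,\lambda)$, with $\lambda>0$, which solves (EV) and satisfies
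$$
f=\Phi(E+\lambda,L)\in C^1_c(\mathbb R^6),\qquad \iint f\,dx\,dp=M .
$$
We require that $g$ be symmetric, of class $C^3$ and geodesically complete, that $\partial_0$ be timelike, and that $\partial^j(g-\eta)=O(|x|^{-1-j})$ for $j\le2$. Here $\eta=\mathrm{diag}(-1,1,1,1)$.

A *Newtonian state* is a triple $(U,f,\lambda)$, with $\lambda>0$, $f\not\equiv0$ and $U\in C^2$ symmetric, such that
$$
f=\Phi\big(\tfrac12|p|^2+U+\lambda,L\big),\qquad \Delta U=4\pi\rho_f,\quad \rho_f:=\int f\,dp,\qquad U(\infty)=0. \tag{VP}
$$
We write $(g_c,f_c,\lambda_c)\to(U,f,\lambda)$ if $\lambda_c\to\lambda$, $c^2(g_c-\eta)\to-2UI_4$ in $C^2_b$, and $f_c\to f$ uniformly with supports in a fixed ball.

**Theorem 1.1.** *Let $\Phi(E,L)=(-E)_+^k\psi(L)$, where $1<k<3/2$ and $\psi\in C^{1,\beta}_{loc}(\mathbb R)$ is bounded, nonnegative and not identically zero. There is $M_0\ge0$ such that, for every $M>M_0$ and all large $c$, there is a normalized solution $(g_c,f_c,\lambda_c)$ of mass $M$. Every sequence $c_j\to\infty$ has a subsequence along which these solutions converge to a ground state of (VP). If $\liminf_{L\to+\infty}\psi(L)>0$, one can take $M_0=0$.*

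Ground states are defined in Section 3. If $\psi=0$ on $[-L_0,L_0]$, the matter stays away from the axis, uniformly in $c$. No spherically symmetric state has this property. If $\psi=0$ on $(-\infty,L_0]$ with $L_0>0$, the total angular momentum $\iint Lf_c$ is at least $L_0M$.

The next theorem does not require the Newtonian state to be a minimizer.

**Theorem 1.2.** *Assume $(\Phi_1)$ and $(\Phi_2)$. Let $(U,f,\lambda)$ be a Newtonian state of mass $M$, with $U$ strictly increasing in $|z|$. Then there are $N\ge0$ and $\phi_1,\dots,\phi_N\in C_c^\infty(\mathbb R^2)$ such that, for all large $c$, there is a normalized solution of mass $M$ with ansatz*
$$
\Phi_c=\Big(1+\sum_{i=1}^N\sigma_i(c)\phi_i\Big)\Phi,\qquad \sigma_i(c)=O(1/c),
$$
*and $(g_c,f_c,\lambda_c)\to(U,f,\lambda)$ as $c\to\infty$.*

The condition on $U$ holds whenever $\rho_f$ is nonincreasing in $|z|$.

To describe the disks, let $n\ge3$ be an integer and let $a$ be a polynomial which is positive on $[0,1]$. Set
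$$
\rho_\delta(x)=\delta^{-1}a(r^2)\big(1-r^2-z^2/\delta^2\big)_+^n,\qquad \mathcal D_\delta=\{r^2+z^2/\delta^2\le1\}.
$$
The surface density $\Sigma=\int\rho_\delta\,dz=C_na(r^2)(1-r^2)_+^{n+1/2}$ does not depend on $\delta$. Let $U_0$ be the Newtonian potential of the layer $\Sigma$ on $\{z=0\}$. We assume that its circular orbits are radially stable:

$(\Sigma_1)$ $\big(\partial_r^2+3r^{-1}\partial_r\big)U_0(r,0)>0$ for all $r\ge0$.

For example, $(\Sigma_1)$ holds for $n=4$ and constant $a$; see the Appendix.

**Theorem 1.3.** *Assume $(\Sigma_1)$. For every small $\delta>0$ and all $c\ge c(\delta)$, there is a normalized solution of mass $\int\rho_\delta$ with the following properties. As $c\to\infty$, $\rho_{f_c}\to\rho_\delta$ uniformly, and $\operatorname{supp}\rho_{f_c}\to\mathcal D_\delta$ in the Hausdorff distance. The particles move on nearly circular orbits:*
$$
\lim_{\delta\to0}\ \limsup_{c\to\infty}\ \sup_{\operatorname{supp}f_c}\Big|p-\sqrt{r\,\partial_rU_0(r,0)}\;e_\varphi\Big|=0 .
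$$

If $(g,f)$ solves (EV), then $g$ and $cf(x,cp)$ solve it with $c=1$. Hence the theorems also give solutions of the same shapes for a fixed speed of light, with mass $M/c^2$. Their gravitational fields are weak.

Section 2 sets up the variational problem. Sections 3, 4 and 5 prove Theorems 1.1, 1.2 and 1.3.

**Notations.**

- $C$ and $C'$ are positive constants whose values may vary.
- $I_4$ is the identity matrix, and $\mathbf e^{\mu\nu}=\delta^\mu_0\delta^\nu_0$.
- $e_\varphi$ is the azimuthal unit vector. The cylindrical components of $p$ are $(p_r,v,p_z)$, so $L=rv$.
- $U_f=-|x|^{-1}*\rho_f$, and $\Delta'=\partial_1^2+\partial_2^2$.

## 2 Preliminary Results

Fix $\alpha=\beta/2$. Let $C^{j,\alpha}_\tau$ be the weighted Hölder space with norm
$$
\sup_x\ \langle x\rangle^\tau\big\|u\big(x+\tfrac12\langle x\rangle\,\cdot\,\big)\big\|_{C^{j,\alpha}(B_1)} .
$$
We quote two classical results.

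**Lemma 2.1** ([16, Theorem 9.2]). *For $0<\tau<1$, the map $\Delta:C^{2,\alpha}_\tau(\mathbb R^3)\to C^{0,\alpha}_{\tau+2}(\mathbb R^3)$ is an isomorphism.*

**Lemma 2.2** (Ferrers' theorem, [11]). *The Newtonian potential of a polynomial density of degree $j$ on a solid ellipsoid agrees, inside the ellipsoid, with a polynomial of degree at most $j+2$.*

Let $X$ be the space of symmetric tensor fields $h_{\mu\nu}=h_{\nu\mu}$ in $C^{2,\alpha}_{3/4}$. Let $Y$ be the corresponding space of fields $y^{\mu\nu}$ in $C^{0,\alpha}_{11/4}$. We pair $Y\times\mathbb R$ with $X\times\mathbb R$ by $\langle(y,t),(h,\lambda)\rangle=\int y^{\mu\nu}h_{\mu\nu}+t\lambda$.

Put $\varepsilon=1/c$ and $g=\eta+\varepsilon^2h$. Raising indices with $\eta$, and with $\partial_0=0$, define
$$
\bar h=h-\tfrac12\eta\operatorname{tr}_\eta h,\qquad F^\nu=\partial_\mu\bar h^{\mu\nu},\qquad \Pi^{\mu\nu}=\partial^\mu F^\nu+\partial^\nu F^\mu-\eta^{\mu\nu}\partial_\kappa F^\kappa .
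$$
The linearization of $2G^{\mu\nu}$ at $\eta$ is $-\Delta\bar h^{\mu\nu}+\Pi^{\mu\nu}$. Therefore
$$
\mathcal G_\varepsilon(h):=2c^2\sqrt{-g}\,G-\Pi=-\Delta\bar h+\varepsilon^2\big(A_1(\varepsilon^2h)\,h\nabla^2h+A_2(\varepsilon^2h)\nabla h\nabla h\big), \tag{2.1}
$$
where $A_1,A_2$ are analytic near $0$. Consider the first-order Einstein–Hilbert action with a gauge-fixing term,
$$
\mathcal A_\varepsilon(h)=\int\Big(-\frac{c^4}{16\pi}\sqrt{-g}\,g^{\mu\nu}\big(\Gamma^\kappa_{\mu\iota}\Gamma^\iota_{\nu\kappa}-\Gamma^\kappa_{\mu\nu}\Gamma^\iota_{\kappa\iota}\big)+\frac{F_\nu F^\nu}{32\pi}\Big)dx .
$$
Its integrand is a quadratic form in $\nabla h$, with coefficients analytic in $\varepsilon^2h$. So $\mathcal A_\varepsilon:X\to\mathbb R$ and $\mathcal G_\varepsilon:X\to Y$ are smooth in $(\varepsilon,h)$ when $\varepsilon^2\|h\|_X$ is small, including at $\varepsilon=0$. The usual variation formula gives
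$$
d\mathcal A_\varepsilon(h)\dot h=\frac1{32\pi}\int\mathcal G_\varepsilon(h)^{\mu\nu}\dot h_{\mu\nu},
$$
since the boundary terms on $|x|=R$ are $O(R^{-1/2})$.

Next write $g^{\mu\nu}=\eta^{\mu\nu}-\varepsilon^2\gamma^{\mu\nu}$. The function $\gamma$ is analytic in $(\varepsilon,h)$, and $\gamma^{\mu\nu}=h^{\mu\nu}$ at $\varepsilon=0$. The mass shell equation reads
$$
2E+\varepsilon^2E^2=|p|^2-\gamma^{00}(1+\varepsilon^2E)^2+2\varepsilon(1+\varepsilon^2E)\gamma^{0i}p_i-\varepsilon^2\gamma^{ij}p_ip_j .
$$
For bounded $(h,p)$ and small $|\varepsilon|$, it defines a smooth function
$$
E=H(\varepsilon,h,p)=\tfrac12|p|^2-\tfrac12h_{00}+O(\varepsilon). \tag{2.2}
$$
For $\varepsilon\ge0$ the energy is convex in $p$, so (2.2) shows that it is positive outside a fixed ball. All $p$-integrals in this section are taken over that ball.

Differentiating the mass shell equation gives $\partial H/\partial h_{\mu\nu}=-\varepsilon p^\mu p^\nu/(2p^0)$. Hence, for $f=\Phi(H+\lambda,L)$,
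$$
\mathcal T^{\mu\nu}:=-2\int f\,\frac{\partial H}{\partial h_{\mu\nu}}\,dp=c^{-2}\sqrt{-g}\,T^{\mu\nu}.
$$
At $\varepsilon=0$ the integral equals $\rho_f\,\mathbf e^{\mu\nu}$.

Let $\Psi(E,L)=\int_E^\infty\Phi(E',L)\,dE'$. For $Z=(h,\lambda)$, define
$$
S_\varepsilon(Z)=\mathcal A_\varepsilon(h)-\iint\Psi(H+\lambda,L)\,dx\,dp-\lambda M,
$$
$$
\mathcal E_\varepsilon(Z)=\Big(\frac{\mathcal G_\varepsilon(h)-16\pi\mathcal T}{32\pi},\ \iint f-M\Big)\in Y\times\mathbb R .
$$
Note that $\bar h^{\mu\nu}=-4U\mathbf e^{\mu\nu}$ if and only if $h=-2UI_4$. By Lemma 2.1, the zeros of $\mathcal E_0$ are exactly the pairs $(-2UI_4,\lambda)$ given by Newtonian states of mass $M$.

**Lemma 2.3.** *Assume $(\Phi_1)$ and fix $R>1$. For $\|h\|_X<R$, $R^{-1}<\lambda<R$ and small $|\varepsilon|$, the following hold.*

*(i) The functions $f$ are supported in a fixed ball. The maps $S$ and $\mathcal E$ are $C^1$ in $(\varepsilon,Z)$, and $dS_\varepsilon(Z)\zeta=\langle\mathcal E_\varepsilon(Z),\zeta\rangle$.*

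*(ii) The operator $\mathcal L_Z=D\mathcal E_0(Z)$ is Fredholm of index zero, and is symmetric for the pairing.*

*Proof.* By (2.2) and the decay of $h$, we have $H+\lambda>0$ for large $|x|$, uniformly. This gives the support property.

The tensor $\mathcal T$ is a $C^{1,\beta}$ function of $(\varepsilon,\lambda,x,h(x))$. Its first derivatives, evaluated along $h$, are bounded in $C^{0,\beta}$ and depend continuously on $(\varepsilon,Z)$ in the supremum norm. By interpolation they depend continuously in $C^{0,\alpha}$. So $\mathcal E$ is $C^1$, and the formula for $dS$ follows by differentiation.

For $\zeta=(\dot h,\dot\lambda)$, put $\omega_\zeta=\dot\lambda-\frac12\dot h_{00}$. Put also $m=\int\partial_E\Phi(H+\lambda,L)\,dp\in C_c^{0,\beta}$. Then
$$
\mathcal L_Z\zeta=\Big(-\frac1{32\pi}\Delta\bar{\dot h}-\frac12m\,\omega_\zeta\,\mathbf e,\ \int m\,\omega_\zeta\Big). \tag{2.3}
$$
This is symmetric. It is a compact perturbation of the isomorphism $\zeta\mapsto(-\Delta\bar{\dot h}/32\pi,\dot\lambda)$. ∎

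**Lemma 2.4.** *In the setting of Lemma 2.3, if $\varepsilon>0$ is small and $\mathcal E_\varepsilon(h,\lambda)=0$, then $(g,f,\lambda)$ is a normalized solution of mass $M$.*

*Proof.* The principal part of (2.1) is a small perturbation of the Laplacian, and $\mathcal T\in C^{1,\beta}$. Schauder estimates for difference quotients give $h\in C^{3,\alpha}_{loc}$.

Since $g$ is stationary and axisymmetric, $f$ solves the Vlasov equation, and so $\nabla_\mu T^{\mu\nu}=0$. The equation $\mathcal E_\varepsilon=0$ says that
$$
\Pi^{\mu\nu}=2c^2\sqrt{-g}\,\big(G^{\mu\nu}-8\pi c^{-4}T^{\mu\nu}\big).
$$
The Bianchi identity now gives
$$
\Delta F^\nu=\partial_\mu\Pi^{\mu\nu}=-\Gamma^\nu_{\mu\kappa}\Pi^{\mu\kappa}.
$$
We have $|\Gamma|\le C\varepsilon^2/|x|$ and $F\in C^{1,\alpha}_{7/4}$. Multiply by $F^\nu$, sum over $\nu$, and use Hardy's inequality. This yields
$$
\|\nabla F\|_{L^2}^2\le C\varepsilon^2\|\nabla F\|_{L^2}^2 .
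$$
Thus $F=0$ and $\Pi=0$, so (EV) holds.

By (2.1), $\Delta\bar h\in C^{0,\alpha}_{7/2}$. Its Newtonian potential is $O(|x|^{-1})$, and scaled Schauder estimates give the decay of the derivatives.

Finally, $g(\dot x,\dot x)$ and $g(\dot x,\partial_0)$ are constant along a geodesic. Since $g$ is uniformly close to $\eta$, they bound the coordinate velocity $\dot x$. Hence $g$ is geodesically complete. ∎

## 3 The existence of normalized solutions

In this section $\Phi=(-E)_+^k\psi(L)$ is as in Theorem 1.1, and $n=k+3/2<3$. After decreasing $\beta$, this ansatz satisfies $(\Phi_1)$.

### 3.1 The limit problem

For symmetric $f\ge0$ which vanish where $\psi(L)=0$, set $\mathcal H=\mathsf T+\mathsf C-\mathsf D$, where
$$
\mathsf T=\frac12\iint|p|^2f,\qquad \mathsf C=\frac k{k+1}\iint\psi^{-1/k}f^{1+1/k},\qquad \mathsf D=\frac12\iint\frac{\rho_f(x)\rho_f(x')}{|x-x'|}.
$$
Let $e_M$ be the infimum of $\mathcal H$ over such $f$ with mass $M$ and $\mathsf T+\mathsf C<\infty$. A minimizer is called a *ground state*.

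Since $k>1$, we have
$$
\mathcal H(tf)\le t^2\mathcal H(f)\quad\text{for }t\ge1, \tag{3.1}
$$
and $\mathcal H(tf)\to-\infty$ as $t\to\infty$ if $f\neq0$. So there is $M_0\ge0$ with $e_M<0$ for all $M>M_0$.

Suppose that $\liminf_{L\to+\infty}\psi>0$. Take $f$ of mass $M$, constant on
$$
\{R<r<2R,\ |z|<R,\ P<v<2P,\ |p_r|<P,\ |p_z|<P\},\qquad P=\theta R^{-1/2},
$$
and zero elsewhere. For large $R$,
$$
\mathcal H(f)\le (C\theta^2-C')R^{-1}+C_\theta R^{-3/(2k)} .
$$
This is negative if $\theta$ is small and then $R$ is large. So $M_0=0$ is allowed in this case. From now on we fix $M>M_0$.

**Proposition 3.1.** *Ground states exist, and each of them gives a Newtonian state $(U_f,f,\lambda_f)$. The set $\mathcal K$ of the corresponding pairs $(-2U_fI_4,\lambda_f)$ is compact in $X\times(0,\infty)$.*

*Proof.* Since $\psi$ is bounded, Young's inequality gives, for every $t>0$,
$$
\int\Big(\tfrac12|p|^2f+\tfrac k{k+1}\psi^{-1/k}f^{1+1/k}\Big)dp\ \ge\ t\rho_f-Ct^{n+1}.
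$$
Optimizing in $t$ gives $\int\rho_f^{1+1/n}\le C(\mathsf T+\mathsf C)$. By the Hardy–Littlewood–Sobolev inequality,
$$
\mathsf D\le C\|\rho_f\|_{6/5}^2\le C(\mathsf T+\mathsf C)^{n/3}.
$$
So $e_M>-\infty$, and $\mathsf T,\mathsf C,\mathsf D$ are bounded along minimizing sequences.

The symmetric decreasing rearrangement of $f$ in $z$, at fixed $(x_1,x_2,p)$, preserves the mass, $\mathsf T$ and $\mathsf C$. It strictly increases $\mathsf D$ unless the density is already nonincreasing in $|z|$ [17, Theorems 3.7 and 3.9]. So all ground states have such densities, and we may choose a minimizing sequence $f_j$ which does too. Together with axial symmetry, this monotonicity gives
$$
\int_{B_R(x)}\rho\le C_R/|x| . \tag{3.2}
$$

Along a subsequence, $f_j\rightharpoonup f$ in $L^{1+1/k}$. By the bound on $\mathsf T$, also $\rho_{f_j}\rightharpoonup\rho_f$ in $L^{1+1/n}$. In $\mathsf D(f_j)$, the regions $|x-x'|<1/R$ and $|x-x'|>R$ contribute little for large $R$, uniformly in $j$, because $1+1/n>6/5$. By (3.2), so does the remaining region with $|x|$ large. The rest converges by weak convergence. Hence $\mathsf D(f_j)\to\mathsf D(f)$ and $\mathcal H(f)\le e_M<0$.

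Put $t=M/\iint f\ge1$. Then (3.1) gives $e_M\le t^2e_M$. So $t=1$, and $f$ is a ground state.

Now let $f$ be any ground state. Its Euler–Lagrange equation is $f=\Phi(\frac12|p|^2+U_f+\lambda_f,L)$, where
$$
\lambda_fM=2\mathsf D-\mathsf T-(1+1/k)\mathsf C\ \in[-2e_M,\,C].
$$
The following bounds are uniform over all ground states. We have $\rho_f\le C|U_f|^n$ and $\|U_f\|_6\le C$. So $\rho_f$ is bounded in $L^1\cap L^2$, and then $U_f$ and $\rho_f$ are bounded in $L^\infty$. By (3.2), $U_f\to0$ at infinity uniformly. Thus the sets $\{U_f<-\lambda_f\}$ lie in a fixed ball, and $\rho_f$ is bounded in $C^1$.

Lemma 2.1 and the Arzelà–Ascoli theorem show that $\mathcal K$ is precompact. It is closed, because convergence of $(U_f,\lambda_f)$ implies uniform convergence of $f$ and convergence of $\mathcal H(f)$. ∎

### 3.2 Reduction and minimization

Let $\mathcal N$ be the set of $Z\in X\times(0,\infty)$ at which all components of $\mathcal E_0$ vanish, except possibly the $00$ component. Thus $Z\in\mathcal N$ means that $Z=(-2UI_4,\lambda)$ and that $f=\Phi(\frac12|p|^2+U+\lambda,L)$ has mass $M$. The second condition says that $\lambda$ maximizes the concave function $S_0(h,\cdot)$. Since $\partial_\lambda^2S_0=\int m<0$ there, $\lambda$ is a $C^1$ function of $U$.

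**Lemma 3.2.** *On $\mathcal N$ we have $S_0\ge e_M$, with equality exactly on $\mathcal K$.*

*Proof.* For $Z\in\mathcal N$ we have $\mathcal A_0(h)=\frac1{8\pi}\int|\nabla U|^2$ and
$$
-\Psi=\tfrac k{k+1}\psi^{-1/k}f^{1+1/k}+\big(\tfrac12|p|^2+U+\lambda\big)f .
$$
Using $\Delta U_f=4\pi\rho_f$, we obtain
$$
S_0(Z)=\mathcal H(f)+\frac1{8\pi}\int|\nabla U-\nabla U_f|^2 ,
$$
and the lemma follows. ∎

Choose linearly independent symmetric functions $\chi_1,\chi_2,\ldots\in C_c^\infty(\mathbb R^3)$ such that no nonzero continuous symmetric function is orthogonal to all of them. For $N\geq1$, put
$$
PZ=\Big(\int h_{00}\chi_i\Big)_{i\le N}\in\mathbb R^N,\qquad P^*\xi=\Big(\sum_{i\le N}\xi_i\chi_i\,\mathbf e,\ 0\Big).
$$

**Lemma 3.3.** *For large $N$, the operator $\mathcal L_Z+P^*P$ is invertible for every $Z\in\mathcal K$, and $P$ is injective on $\mathcal K$.*

*Proof.* Let $Z\in\mathcal K$ and $(\mathcal L_Z+P^*P)\zeta=0$. Then $\mathcal L_Z\zeta$ has only a $00$ component. By (2.3), $\zeta$ is the initial velocity of a $C^1$ curve $Z_t$ in $\mathcal N$ through $Z$. Along this curve,
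$$
\tfrac d{dt}S_0(Z_t)=t\langle\mathcal L_Z\zeta,\zeta\rangle+o(t).
$$
Lemma 3.2 gives $0\le\langle\mathcal L_Z\zeta,\zeta\rangle=-|P\zeta|^2$. So $P\zeta=0$ and $\mathcal L_Z\zeta=0$. By Lemma 2.3, $\mathcal L_Z+P^*P$ is therefore invertible if and only if $P$ is injective on $\ker\mathcal L_Z$.

This kernel is finite-dimensional, and its elements are determined by $\dot h_{00}$. So invertibility holds for some $N$, and it persists when $N$ increases. It is also an open condition in $Z$. By compactness, one $N$ works on all of $\mathcal K$.

The map $\mathcal E_0+P^*P$ is then locally injective near each point of $\mathcal K$, and it equals $P^*P$ on $\mathcal K$. So, for some $\theta>0$, $P$ separates all distinct points of $\mathcal K$ at distance less than $\theta$. The remaining pairs form a compact set, and points of $\mathcal K$ are determined by $h_{00}$. A larger $N$ separates these pairs too. ∎

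**[Proof of Theorem 1.1]** By Lemma 3.3, the map
$$
(\varepsilon,Z)\mapsto\big(\varepsilon,\ \mathcal E_\varepsilon(Z)+P^*PZ\big)
$$
is injective on the compact set $\{0\}\times\mathcal K$, and is a local diffeomorphism at each of its points. Hence it is a diffeomorphism on a neighbourhood of this set. We obtain a compact neighbourhood $\mathcal V$ of $P\mathcal K$ in $\mathbb R^N$ and a $C^1$ map $Z(\varepsilon,\xi)$, defined for small $|\varepsilon|$ and $\xi\in\mathcal V$, such that
$$
\mathcal E_\varepsilon(Z(\varepsilon,\xi))=P^*\big(\xi-PZ(\varepsilon,\xi)\big),\qquad Z(0,PZ_0)=Z_0\ \text{ for }Z_0\in\mathcal K. \tag{3.3}
$$
Define the reduced functional
$$
\mathcal J_\varepsilon(\xi)=S_\varepsilon(Z(\varepsilon,\xi))+\tfrac12|PZ(\varepsilon,\xi)-\xi|^2 .
$$
By (3.3), $\nabla\mathcal J_\varepsilon(\xi)=\xi-PZ(\varepsilon,\xi)$. So its critical points give zeros of $\mathcal E_\varepsilon$.

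Also by (3.3), $Z(0,\xi)\in\mathcal N$. Lemma 3.2 shows that $\mathcal J_0\ge e_M$, with equality exactly on $P\mathcal K$.

Let $\xi_\varepsilon$ minimize $\mathcal J_\varepsilon$ on $\mathcal V$. Since $\mathcal J_\varepsilon\to\mathcal J_0$ uniformly, $\operatorname{dist}(\xi_\varepsilon,P\mathcal K)\to0$. Thus $\xi_\varepsilon$ is an interior critical point for small $\varepsilon$, and $\operatorname{dist}(Z(\varepsilon,\xi_\varepsilon),\mathcal K)\to0$. Lemma 2.4 gives the normalized solutions. The compactness of $\mathcal K$ and (2.2) give their convergence. ∎

## 4 Newtonian states as nonrelativistic limits

Let $(U,f,\lambda)$ be as in Theorem 1.2. For $\phi\in C_c^\infty(\mathbb R^2)$, put
$$
\rho[\phi]=\int(\phi\Phi)\big(\tfrac12|p|^2+U+\lambda,L\big)\,dp .
$$

**Lemma 4.1.** *Let $\omega$ be a continuous symmetric function with $\int\omega\,\rho[\phi]=0$ for all $\phi$. Then $\omega=0$ on $\{\rho_f>0\}$.*

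*Proof.* By continuity, it suffices to consider a point $x_*$ off the axis with $\rho_f(x_*)>0$. Put $V_L=U+\lambda+L^2/(2r^2)$. By $(\Phi_2)$, there are $E_*<0$, an open interval $I$ with $0\notin\bar I$, and $L_*\in I$, such that
$$
\Phi>0\ \text{ on }(-\infty,E_*)\times I,\qquad V_{L_*}(x_*)<E_* .
$$
The functions $\phi\Phi$ approximate uniformly every continuous function with compact support in this strip.

In cylindrical coordinates, $dx\,dp=d\varphi\,dr\,dz\,dp_r\,dp_z\,dL$. We test with products of a function of $E$ and a function of $L$, and integrate out $(p_r,p_z)$. This gives
$$
\iint\omega\,\chi(V_L)\,dr\,dz=0\qquad(L\in I)
$$
for every smooth $\chi$ with support in $(-\infty,E_*)$. The sets $\{V_L\le E_*\}$ lie in a fixed compact subset of $\{r>0\}$, so we may differentiate $j$ times in $L^2$. Every admissible $\chi$ is the $j$-th derivative of another admissible function. Hence
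$$
\iint\omega\,r^{-2j}\chi(V_{L_*})\,dr\,dz=0\qquad\text{for all }j\ge0\text{ and all such }\chi .
$$

Let $O=\{V_{L_*}<E_*,\ z\ge0\}$. The functions $r^{-2j}\chi(V_{L_*})$ span a subalgebra of $C_0(O)$ with no common zero. It separates points, because $U$ is strictly increasing in $z\geq0$. Since $\omega$ is even in $z$, the Stone–Weierstrass theorem gives $\omega=0$ on $O$. In particular $\omega(x_*)=0$. ∎

**[Proof of Theorem 1.2]** Let $Z_0=(-2UI_4,\lambda)$, $\mathcal L=\mathcal L_{Z_0}$ and $N=\dim\ker\mathcal L$. Since $\mathcal L$ is symmetric and has index zero,
$$
\operatorname{ran}\mathcal L=\{y:\langle y,\zeta\rangle=0\ \text{ for all }\zeta\in\ker\mathcal L\}.
$$
Replacing $\Phi$ by $(1+\phi)\Phi$ adds to $\mathcal E_0(Z_0)$ the vector
$$
y_\phi=\Big(-\tfrac12\rho[\phi]\,\mathbf e,\ \int\rho[\phi]\Big),\qquad\text{and}\qquad\langle y_\phi,\zeta\rangle=\int\omega_\zeta\,\rho[\phi].
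$$

Suppose that $\zeta\in\ker\mathcal L$ annihilates every $y_\phi$. By Lemma 4.1, $\omega_\zeta=0$ on $\{\rho_f>0\}$. Outside this set $m=0$, because the nonnegative $C^1$ function $\Phi$ has zero derivative wherever it vanishes. So $m\,\omega_\zeta\equiv0$. Then (2.3) gives $\dot h=0$, and $\omega_\zeta=0$ on $\{\rho_f>0\}$ gives $\dot\lambda=0$.

Consequently there are $\phi_1,\dots,\phi_N$ such that the $y_{\phi_i}$ span a complement of $\operatorname{ran}\mathcal L$. Consider $\mathcal E_\varepsilon(Z_0+\zeta)$ for the ansatz $(1+\sum\sigma_i\phi_i)\Phi$, with $\zeta$ in a closed complement of $\ker\mathcal L$. This map is affine in $\sigma$ and $C^1$ in $(\varepsilon,\zeta,\sigma)$. Its derivative in $(\zeta,\sigma)$ at the origin is an isomorphism.

The implicit function theorem gives zeros with $(\zeta,\sigma)=O(\varepsilon)$. For small $\varepsilon$ the new ansatz is nonnegative, so Lemma 2.4 applies. The convergence follows from (2.2). ∎

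## 5 Thin disks

By Theorem 1.2, the task is to realize $\rho_\delta$ as the density of a Newtonian state. In this section $n\geq3$ is the integer in the definition of $\rho_\delta$, and $k=n-3/2$. The parameter $\delta$ is small, and constants do not depend on it.

### 5.1 The density as a function of the potential

Let $U_\delta=-|x|^{-1}*\rho_\delta$, $s=r^2$ and $u_\delta(s)=U_\delta(\sqrt s,0)$. The horizontal derivatives of $\rho_\delta$ up to order three are $O(1/\delta)$, and are supported in $\mathcal D_\delta$. So those of $U_\delta$ are uniformly bounded. Moreover $U_\delta\to U_0$ uniformly on $\mathbb R^3$. Each $U_\delta$, including $U_0$, is strictly increasing in $|z|$.

By Lemma 2.2, $U_\delta$ agrees on $\mathcal D_\delta$ with a polynomial $\tilde U$ in $(s,z^2)$ of bounded degree. Its restriction $\tilde u_\delta(s)$ to $z=0$ converges on $[0,1]$. It therefore converges coefficientwise to a polynomial $\tilde u_0$.

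Put $\zeta=z/\delta$ and $y=1-s-\zeta^2$. Poisson's equation becomes
$$
\tilde U=\tilde u_\delta+\mathcal I\big(4\pi\delta\,a\,y^n-\delta^2\Delta'\tilde U\big),
$$
where $\mathcal I$ is double integration in $\zeta$ from $0$. The operator $\mathcal I\Delta'$ lowers the degree in $s$, so iteration terminates. It gives
$$
\tilde U=\tilde u_\delta+4\pi\delta\,\mathcal I(ay^n)-\tfrac12\delta^2\zeta^2\Delta'\tilde u_\delta+O(\delta^3).
$$
Error terms here and in (5.1) are polynomials of bounded degree, estimated coefficientwise.

Regard $\tilde U$ as a polynomial in $(s,y)$, and define
$$
B(s)=\tilde U|_{y=0},\qquad q(s,y)=B(s)-\tilde U,\qquad q_0(s)=q(s,1-s)=B(s)-\tilde u_\delta(s).
$$
Thus $B$ is the potential on $\partial\mathcal D_\delta$, and $B\to\tilde u_0$. With $\nu=-\frac12\Delta'\tilde u_0$, we get
$$
\partial_yq=2\pi\delta\,a(s)\int_0^1\big((1-t^2)(1-s)+t^2y\big)^n\,dt+\delta^2\big(\nu(s)+o(1)\big). \tag{5.1}
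$$
In the plane $z=0$ and for $r>1$, we have $-\Delta'U_0=\int\Sigma(x')|x-x'|^{-3}dx'$. Since $U_0(\cdot,0)$ is $C^2$, it follows that $\nu(1)>0$. Also, (5.1) gives
$$
0\le q_0(s)\le C\big(\delta(1-s)^{n+1}+\delta^2(1-s)\big),\qquad 0\le s\le1. \tag{5.2}
$$

On $\mathcal D_\delta$ the function $q$ is strictly increasing in $y$, so we can write $\rho_\delta=\varrho(s,q)$ there. For $s_0\in[0,1]$, introduce the scales
$$
d=\max\{1-s_0,\delta^{1/n}\},\qquad Q=\delta d^{\,n+1},\qquad R_*=\delta^{-1}d^{\,n}Q^{-n}.
$$
By (5.2), $q_0(s_0)\le CQ\le C\delta d^2$.

**Lemma 5.1.** *There is $\theta>0$ such that, for all small $\delta$ and all $s_0\in[0,1]$, the function $\varrho$ extends holomorphically to*
$$
\Omega(s_0)=\big\{(s,q)\in\mathbb C^2:\ |s-s_0|<\theta d,\ \operatorname{dist}(q,[0,q_0(s_0)])<\theta Q\big\}.
$$
*There, $\varrho$ is divisible by $q^n$, and $\varrho_{qq}=q^{n-2}R(s,q)$ with $|R|\le R_*/\theta$ and $\operatorname{Re}R\ge\theta R_*$. The extensions agree on overlaps.*

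*Proof.* It suffices to find $\theta$ along a subsequence of an arbitrary sequence $(\delta,s_0)$ with $\delta\to0$. Put $s=s_0+d\hat s$, $y=d\hat y$ and $q=Q\hat q$.

By (5.1), along a subsequence $s_0\to s_*$, $(1-s_0)/d\to y_*\in[0,1]$, and the polynomials $\hat q(\hat s,\hat y)$ converge. At $\hat s=0$ the limit satisfies
$$
\hat q_{\hat y}=2\pi a(s_*)\int_0^1\gamma(t)^n\,dt+\nu_*,\qquad \gamma(t)=(1-t^2)y_*+t^2\hat y,\qquad \nu_*=\lim\frac{\delta\,\nu(s_0)}{d^n}.
$$
If $\lim\delta/d^n>0$, then $s_*=1$ and $\nu_*>0$. Otherwise $\nu_*=0$ and $y_*=1$. In both cases $\hat q_{\hat y}>0$ for $0\le\hat y\le y_*$.

On this interval, $\gamma\ge\hat y$ and $\gamma$ is nonincreasing in $t$. Chebyshev's integral inequality gives
$$
\hat y\,\hat q_{\hat y\hat y}\le2\pi a(s_*)\,n\int_0^1t^2\gamma^n\,dt\le\frac n3\,\hat q_{\hat y}.
$$
Since $n-1>n/3$, the function
$$
\frac{\partial^2_{\hat q}(\hat y^n)}{\hat q^{\,n-2}}=\frac{n}{\hat q_{\hat y}^{\,2}}\Big(\frac{\hat y}{\hat q}\Big)^{n-2}\Big(n-1-\frac{\hat y\,\hat q_{\hat y\hat y}}{\hat q_{\hat y}}\Big)
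$$
is positive on the segment $\{0\}\times[0,y_*]$.

The limit map $(\hat s,\hat y)\mapsto(\hat s,\hat q)$ is biholomorphic near this segment. For nearby polynomials, the inverse maps exist on a fixed neighbourhood of its image and converge uniformly there. Since $\varrho=\delta^{-1}a(s)d^n\hat y^n$, this gives the extension and the bounds.

The domains $\Omega(s_0)$ are convex, and each inverse is the branch with $y(s,0)=0$. So the extensions agree on overlaps. ∎

### 5.2 The distribution function

Assumption $(\Sigma_1)$ says that $2u_0'+su_0''>0$ on $[0,\infty)$. This implies $u_0'>0$. Define
$$
\varpi(s)=\sqrt{2B'(s)},\qquad \ell(s)=s\varpi(s),\qquad b(\ell(s))=B(s)+sB'(s).
$$
Then $\ell'=(2B'+sB'')/\varpi$ is uniformly positive on $[0,1]$. So $\ell$ is biholomorphic on a fixed complex neighbourhood of $[0,1]$, the function $b$ is well defined, and $b'(\ell(s))=\varpi(s)$. We write $s_L=\ell^{-1}(L)$.

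The function $v\mapsto B(r^2)+\frac12v^2-b(rv)$ has a double zero at $v=r\varpi(r^2)$. Its second derivative there is $\varpi/\ell'>0$. Taking a square root and inverting, we obtain a function $v=V(r,w)$ such that
$$
B(r^2)+\tfrac12V^2-b(rV)=\tfrac12w^2, \tag{5.3}
$$
$$
V(r,0)=r\varpi,\qquad V_w(r,0)=\sqrt{\ell'/\varpi},\qquad V(-r,-w)=-V(r,w).
$$
It is holomorphic and bounded on a fixed neighbourhood of $[-1,1]\times\{0\}$, and is real for real arguments. Put $\Lambda=rV$. We decrease $\theta$ so that the discs of Lemma 5.1 lie in these fixed neighbourhoods.

For a particle with $v=V(r,w)$ and energy $E=\frac12|p|^2+U_\delta$, we have $L=\Lambda(r,w)$ and
$$
J:=b(L)-E=B(s)-U_\delta(x)-\tfrac12\big(p_r^2+p_z^2+w^2\big). \tag{5.4}
$$
The disk will occupy the compact set
$$
\mathcal S=\big\{(x,p):\ x\in\mathcal D_\delta,\ v=V(r,w),\ p_r^2+p_z^2+w^2\le2q\big\}.
$$
On $\mathcal S$ we have $0\le J\le q_0(s)$ and
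$$
|s_L-s|\le Cr|w|\le C\sqrt{s\,q_0(s)} . \tag{5.5}
$$

Define the kernel
$$
K(r^2,w,L)=\frac1{2r}\sum_\pm\frac{(VV_w)(r,\pm w)}{\Lambda(r,\pm w)-L}.
$$
For $|s_L-s_0|<\theta d/4$ and $0\le J<q_0(s_0)+\theta Q$, set
$$
\Theta(J,L)=\frac1{4\pi^2}\int_{t^2<2J}\ \frac1{2\pi i}\oint_{|s-s_0|=\theta d/2}\varrho_{qq}\big(s,J-\tfrac12t^2\big)\,K(s,it,L)\,ds\,dt . \tag{5.6}
$$

**Lemma 5.2.** *The value (5.6) is independent of the admissible $s_0$. We have $\Theta=J^kA(J,L)$, where $A$ is real analytic and positive near the set of values of $(J,L)$ on $\mathcal S$.*

*Proof.* Put the two terms of $K$ over a common denominator. By the parity of $V$, the numerator and the denominator are holomorphic functions of $(s,w^2,L)$. They are real for real arguments, and
$$
K=\frac{\sqrt{\varpi\ell'}\,(\ell(s)-L)+O(w^2)}{(\ell(s)-L)^2+O(w^2)} .
$$
In (5.6) we have $t^2\le C\delta d^2$. All poles lie within $C|t|$ of $s_L$, hence inside every admissible circle. This proves the independence of $s_0$.

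On the circle, $|\ell(s)-L|$ is comparable to $d$. Thus
$$
K=\frac{\sqrt{\varpi\ell'}}{\ell(s)-L}\,\big(1+O(\delta)\big).
$$
Put $q'=J-t^2/2$. By Lemma 5.1 and Cauchy's formula, the contour integral in (5.6), divided by $2\pi i$, equals
$$
(q')^{n-2}\Big(\sqrt{\varpi/\ell'}(s_L)\,R(s_L,q')+O(\delta R_*)\Big).
$$
It is real by conjugation symmetry. The bracket is positive for small $\delta$, since $\operatorname{Re}R\geq\theta R_*$.

The substitution $t=\sqrt{2J}\,\xi$ produces the factor $J^{n-3/2}=J^k$. The remaining factor $A$ is positive. It is analytic also at $J=0$, because $K$ is even in $w$.

Finally, by (5.5), every point of $\mathcal S$ is covered by the choice $s_0=r^2$. ∎

**Lemma 5.3.** *For $x\in\mathcal D_\delta$, we have $\int_{\{p:\,(x,p)\in\mathcal S\}}\Theta(J,L)\,dp=\rho_\delta(x)$.*

*Proof.* By continuity we may fix $r\in(0,1)$. By (5.4), the integral is a function $\mathcal R(q)$ with $\mathcal R(0)=0$ and
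$$
\mathcal R'(q)=2\pi\int_{w^2<2q}\Theta\big(q-\tfrac12w^2,\Lambda(r,w)\big)\,V_w(r,w)\,dw .
$$
By Lemma 5.2, $\mathcal R'$ is analytic on $(0,q_0(s))$. So it suffices to prove $\mathcal R'(q)=\varrho_q(s,q)$ for small $q>0$.

For such $q$, shrink the contour in (5.6) to a small circle around $r^2$, and use the square root as the variable. Each term of $K$ has one simple pole, since $\Lambda_r(r,0)=2r\ell'>0$. The two terms contribute equally after the change $t\mapsto-t$.

Let $r'$ be the root near $r$ of $\Lambda(r',it)=L$, and put $v'=V(r',it)=L/r'$. At fixed $L$,
$$
\partial_tv'=i\,(VV_w/\Lambda_r)(r',it).
$$
Now take $v=V(r,w)$ and $L=rv$. The residue theorem gives
$$
\mathcal R'(q)=\frac1{\pi i}\iint_{w^2+t^2<2q}\varrho_{qq}(r'^2,q')\,dv\wedge dv',\qquad q'=q-\tfrac12(w^2+t^2),
$$
where the disc is oriented by $dw\wedge dt$.

Put $\kappa=r/r'$, so that $v'=\kappa v$. Subtracting the identities (5.3) at $(r',it)$ and at $(r,w)$, we find
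$$
q'=q+B(s/\kappa^2)-B(s)+\tfrac12v^2(\kappa^2-1).
$$
Therefore
$$
\varrho_{qq}\,dv\wedge dv'=\varrho_{qq}\,v\,dv\wedge d\kappa=d\Big(\frac{\varrho_q(s/\kappa^2,q')}{\kappa^2-1}\,d\kappa\Big).
$$
The one-form vanishes on the boundary of the disc, where $q'=0$. The equation $\Lambda(r',it)=\Lambda(r,w)$ gives
$$
\kappa-1=-\frac{\Lambda_w(r,0)}{r\Lambda_r(r,0)}\,(w-it)+O(w^2+t^2).
$$
So the only singularity is at the origin, around which $\kappa-1$ has winding number $-1$. By Stokes' theorem, the double integral equals $\pi i\,\varrho_q(s,q)$. ∎

It remains to exclude particles elsewhere with the same values of $E$ and $L$.

**Lemma 5.4.** *Let $I=\ell([-\delta^{1/2},1+\delta^{3/2}])$. Then $b<0$ on $I$, the set $L(\mathcal S)$ lies in the interior of $I$, and*
$$
\{(x,p):\ L\in I,\ E\le b(L)\}=\mathcal S .
$$

*Proof.* By (5.2) and (5.5), we have $-C\delta\le s_L\le1+C\delta^2$ on $\mathcal S$. This gives the second claim, and with (5.4) one inclusion in the third.

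Let $\ell_0$ and $b_0$ be the limits of $\ell$ and $b$ as $\delta\to0$. By $(\Sigma_1)$, the function $2s^2u_0'$ is strictly increasing. Hence, for $L\in\ell_0([0,1])$, the energy $\frac12|p|^2+U_0$ at fixed $L$ is minimal only on the circular orbit with $r^2=\ell_0^{-1}(L)$. For $L=0$ this orbit is the point $x=p=0$. The minimum is $b_0(L)<0$. It follows that $b<0$ on $I$.

Now let $L\in I$ and $E\le b(L)$. By uniform convergence and compactness, $(x,p)$ lies within $o(1)$ of one of these orbits as $\delta\to0$. So $s\le1+o(1)$, the coordinate $w$ is defined, and (5.4) holds with $J\geq0$.

If $s\le1$, then $U_\delta(x)\le B(s)$. Monotonicity in $|z|$ gives $x\in\mathcal D_\delta$, and so $(x,p)\in\mathcal S$.

Suppose that $s=1+\xi$ with $0<\xi=o(1)$. The bound on third derivatives gives
$$
U_\delta(x)\ge u_\delta(s)\ge\tilde u_\delta(s)-C\xi^3 .
$$
From (5.1) and $\nu(1)>0$ we get $q_0(s)\le-C'\delta^2\xi+C\xi^3$. Since $s_L\le1+\delta^{3/2}$, we also have $\frac12w^2\ge C'(\xi-\delta^{3/2})_+^2$. Hence
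$$
J\le-C'\delta^2\xi+C\xi^3-C'(\xi-\delta^{3/2})_+^2 .
$$
If $\xi\le2\delta^{3/2}$, the first term dominates the second. Otherwise the third term does. In both cases $J<0$, a contradiction. ∎

**[Proof of Theorem 1.3]** Let $\tilde A$ be a smooth positive function on $\mathbb R^2$ which agrees with $A$ on the values of $(J,L)$ on $\mathcal S$. Let $\chi\ge0$ be smooth, supported in the interior of $I$, and equal to $1$ on $L(\mathcal S)$. Put $\lambda=-\max_Ib>0$, and define $\Phi$ by
$$
\Phi(E+\lambda,L)=\chi(L)\,\big(b(L)-E\big)_+^k\,\tilde A\big(b(L)-E,L\big).
$$
Since $k\ge3/2$, this ansatz satisfies $(\Phi_1)$ and $(\Phi_2)$. By Lemmas 5.3 and 5.4, the function $f=\Phi(\frac12|p|^2+U_\delta+\lambda,L)$ has density $\rho_\delta$. So $(U_\delta,f,\lambda)$ is a Newtonian state.

Theorem 1.2 gives normalized solutions converging to it. In particular, $\rho_{f_c}\to\rho_\delta$ uniformly. By (2.2) and Lemma 5.4, every accumulation point of $\operatorname{supp}f_c$ as $c\to\infty$ lies in $\mathcal S$. These two facts give the Hausdorff convergence.

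Finally, $p=r\varpi(r^2)e_\varphi+O(\sqrt\delta)$ on $\mathcal S$, and $r\varpi(r^2)\to\sqrt{r\,\partial_rU_0(r,0)}$ uniformly on $[0,1]$. This proves the last assertion. ∎

## Appendix

**Lemma A.1.** *Assumption $(\Sigma_1)$ holds for $n=4$ and constant $a$.*

*Proof.* The classical formula for densities stratified on similar spheroids [8, §2.5] gives
$$
u_\delta'(s)=\pi a\int_0^\infty\Big(1-\frac s{1+\tau}\Big)_+^4\frac{d\tau}{(1+\tau)^2\sqrt{\delta^2+\tau}} .
$$
Letting $\delta\to0$ and substituting $t=1/(1+\tau)$, we get
$$
u_0'(s)=\pi a\int_0^1(1-st)_+^4\sqrt{\frac t{1-t}}\,dt .
$$
The normalized weight has moments $\frac34,\frac58,\frac{35}{64},\frac{63}{128}$. So for $s=1-\xi\in[0,1]$, the quantity $2u_0'+su_0''$ is a positive multiple of
$$
128-576s+960s^2-700s^3+189s^4=(1-9\xi^2)^2+4\xi^2(3-14\xi+27\xi^2)>0 .
$$
For $s\ge1$, we have $s^2u_0'=\pi a\,s\int_0^1(1-t)^4t^{1/2}(s-t)^{-1/2}dt$. Hence
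$$
(s^2u_0')'=\pi a\int_0^1\Big(\frac s2-t\Big)\sqrt{t(1-t)}\ (1-t)^2\Big(\frac{1-t}{s-t}\Big)^{3/2}dt .
$$
Here $s/2-t\ge1/2-t$. The factor $\sqrt{t(1-t)}$ is symmetric about $t=1/2$, and the product of the last two factors is strictly decreasing in $t$. So the integral is positive. ∎

**Future remark.** Three questions are not addressed here: (1) whether these families continue into the strongly relativistic regime computed in [4]; (2) whether any of the solutions is dynamically stable; (3) whether the correction of the ansatz in Theorem 1.2 can be avoided for the disks of Theorem 1.3.
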